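\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\e{\varepsilon}
\def\vp{\varphi}
\def\vt{\vartheta}
\def\p{\partial}
\def\la{\lambda}
\def\La{\Lambda}
\def\BA{\mathcal A}
\def\BD{\mathcal D}
\def\BE{\mathcal E}
\def\BG{\mathcal G}
\def\BL{\mathcal L}
\def\BR{\mathcal R}
\def\BX{\mathcal X}
\def\BY{\mathcal Y}
\def\DD{\mathbf D}
\def\hh{\mathbf h}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dv{\operatorname{div}}
\def\js{\langle s\rangle}
\def\jX{\langle X\rangle}
\def\qed{\hfill$\Box$}

\title{Geometric optics for all times \\ and the frozen edge of an expanding condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that supercritical geometric optics holds uniformly for $0\le t\le+\infty$ for the defocusing cubic Schr\"odinger equation in $\R^3$, around smooth expanding flows with a physical vacuum boundary. This applies to the ground state released from any harmonic trap. The Painlev\'e II layer at the edge, of initial width $\e^{2/3}$, persists for $t\ll\e^{-1/5}$ and then freezes. The momentum distribution of the scattering state has an edge of width $\e^{3/5}$, with a universal profile which is not the Painlev\'e one.
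\end{abstract}

\section{Introduction}

Our subject is the limit $\e\to0$, uniformly in time, of the Gross--Pitaevskii equation
\begin{equation}\label{NLS}
i\e\,\p_t\Psi^\e+\frac{\e^2}{2}\Delta\Psi^\e=|\Psi^\e|^2\Psi^\e,\qquad t\ge0,\quad \mathbf x\in\R^3 .
\end{equation}
If one writes $\Psi^\e=\sqrt\rho\,e^{i\vp/\e}$ and neglects the quantum pressure, then $(\rho,\nabla\vp)$ solves the compressible Euler equations with pressure $\rho^2/2$.

This approximation was justified by G\'erard \cite{Ge} for analytic data and by Grenier \cite{G} for Sobolev data. Alazard and Carles \cite{AC} and Chiron and Rousset \cite{CR} treated degenerate nonlinearities, and \cite{CR} also describes the boundary layer at a Neumann wall. The modulated energy method \cite{B,LZ} gives the convergence of the density and the current for solutions of finite energy. All these results concern a bounded time interval, and those which describe the wave function require $\sqrt\rho$ to be smooth. For large times, one has the weak limit in the integrable one-dimensional case \cite{JLM}, and dispersive bounds which are uniform in $\e$ \cite{CCH}.

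The basic experiment on Bose--Einstein condensates falls outside both restrictions. A condensate is prepared in the ground state of a trap, the trap is switched off, and the cloud is observed after a long flight. The initial density is close to the Thomas--Fermi profile, which vanishes linearly at its edge, so that $\sqrt\rho\notin H^1$. In the ground state this corner is rounded off in a layer of width $\e^{2/3}$ by the Hastings--McLeod solution \cite{HM} of the Painlev\'e II equation,
\begin{equation}\label{PII}
A''=A^3-ZA,\qquad A\sim\sqrt2\,{\rm Ai}(-Z)\ \text{ at }-\infty,\qquad A\sim\sqrt Z\ \text{ at }+\infty .
\end{equation}
This was predicted in \cite{DPS} and proved by Gallo and Pelinovsky \cite{GP} and by Karali and Sourdis \cite{KS}. After the release, the limit should be an Euler flow with a \emph{physical vacuum} boundary. We refer to \cite{CS,JM,IT} for the local theory of such flows, and to \cite{Si,HJ,SS} for global expanding solutions. For harmonic traps the flow is the scaling solution of Castin and Dum \cite{CD} and of Kagan, Surkov and Shlyapnikov \cite{KSS}. We justify this picture up to $t=+\infty$, and we determine what becomes of the layer.

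\medskip

As in \cite{Ca}, we use the pseudo-conformal change of variables
$$
\Psi^\e(t,\mathbf x)=\frac{e^{i|\mathbf x|^2/(2\e(1+t))}}{(1+t)^{3/2}}\,\psi^\e(\tau,x),\qquad \tau=-\frac1{1+t},\qquad x=\frac{\mathbf x}{1+t},
$$
which turns \eqref{NLS} into
\begin{equation}\label{lens}
i\e\,\p_\tau\psi^\e+\frac{\e^2}2\Delta\psi^\e=|\tau|\,|\psi^\e|^2\psi^\e,\qquad -1\le\tau\le0 .
\end{equation}
This equation is $H^1$-subcritical and its energy is nonincreasing. It is therefore well posed in $C([-1,0],H^1)$, and it preserves the Schwartz class (see \cite{Cz}). The value $\tau=0$ corresponds to $t=+\infty$. If $\Psi_+^\e=\lim_{t\to\infty}e^{-i\e t\Delta/2}\Psi^\e(t)$ is the scattering state, then
$$
\psi^\e(0,x)=e^{-3i\pi/4}\,e^{i|x|^2/(2\e)}\,(2\pi\e)^{-3/2}\int e^{-i\mathbf x\cdot x/\e}\,\Psi^\e_+(\mathbf x)\,d\mathbf x .
$$
Thus $|\psi^\e(0,\cdot)|^2$ is the asymptotic momentum distribution. The limit system is
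\begin{equation}\label{Euler}
\p_\tau\rho+\dv(\rho\nabla\vp)=0,\qquad \p_\tau\vp+\tfrac12|\nabla\vp|^2+|\tau|\rho=0 .
\end{equation}
Our assumption is that the flow expands and stays smooth up to $t=+\infty$:
\begin{itemize}
\item[$(\BA)$] $\Omega_\tau$, $-1\le\tau\le0$, is a smooth family of smooth bounded domains. The pair $(\rho,\vp)$ solves \eqref{Euler} in $Q=\{(\tau,x):x\in\Omega_\tau\}$ and is smooth on $\overline Q$. Moreover $\rho>0$ in $\Omega_\tau$, while $\rho=0$ and $\nabla\rho\ne0$ on $\p\Omega_\tau$.
\end{itemize}

At time $\tau$ a Painlev\'e layer has width $\delta=(\e^2/|\tau|)^{1/3}$, and it needs a time $\delta^2/\e$ to adjust. This exceeds the remaining time $|\tau|$ as soon as $|\tau|\le\eta$, where
$$\eta\equiv\e^{1/5}.$$
The layer should then freeze with width $\eta^3=\e^{3/5}$. This is the usual freeze-out argument \cite{Zu}. The transition is governed by an equation without parameters,
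\begin{equation}\label{model}
i\,\p_sU+\p_X^2U=|s|\,\big(|U|^2-X\big)U,\qquad (s,X)\in\HH\equiv(-\infty,0]\times\R .
\end{equation}

To state the result, we extend $\vp$ to a smooth function with compact support in $x$. We extend $\rho$ to a smooth function $\mu$ which is negative outside $\overline Q$ and equals $-1$ for large $|x|$. We choose a smooth function $k(\tau,x)>0$, equal to $1$ for large $|x|$, constant along the normals near $\p\Omega_\tau$, and such that
$$k^5=\tfrac12|\nabla\rho|^2\quad\text{on }\p\Omega_\tau .$$
Finally $\chi_0\in C_c^\infty(\R^3,[0,1])$ equals $1$ near all the $\overline\Omega_\tau$. The exact amplitude, its approximation and the initial Painlev\'e profile are
$$
a^\e\equiv\psi^\e e^{-i\vp/\e},\qquad
a^\e_{\rm app}\equiv\chi_0\,\eta^{3/2}k\;U\Big(\frac{k\tau}\eta,\frac{\mu}{k^2\eta^3}\Big),\qquad
a^\e_P\equiv\chi_0\,\e^{1/3}k^{5/6}A\Big(\frac\mu{\e^{2/3}k^{5/3}}\Big)\Big|_{\tau=-1}.
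$$
We write $\|\cdot\|$ for the $L^2$ norm in space, $X_\pm=\max(\pm X,0)$, and
$$
\|w\|_\tau\equiv\|w\|_{H^1}+\Big\|\frac w{|\mu(\tau)|+\delta(\tau)}\Big\|,\qquad \delta(\tau)\equiv\e^{2/3}(|\tau|+\eta)^{-1/3}.
$$
A change of order one in the profile of the layer has size of order one in this norm. The distance of the datum to the Painlev\'e profile is
$$
d^\e\equiv\Big(\|a^\e-a_P^\e\|_{\tau}+\frac1\e\big\|\mu_-^{1/2}(a^\e-a^\e_P)\big\|+\frac1\e\big\||a^\e|^2-(a_P^\e)^2\big\|\Big)\Big|_{\tau=-1}.
$$

\begin{theo}\label{main}
Equation \eqref{model} has a smooth solution $U$ on $\HH$ with the following properties.

\noindent{\rm(i)} We have $|U-\sqrt{X_+}|\le C(1+|X|)^{-1}$ on $\HH$, and
$$
|s|^{1/6}U(s,|s|^{-1/3}Z)\to A(Z)\ \text{ in }C^\infty_{loc}\text{ as }s\to-\infty,\qquad |U(0,X)|^2=X+o(X^{-2})\ \text{ as }X\to+\infty .
$$
{\rm(ii)} For every flow satisfying $(\BA)$ there are $C$ and $\e_0>0$ such that, for $0<\e\le\e_0$, every solution $\psi^\e\in C([-1,0],H^1)$ of \eqref{lens} satisfies
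\begin{equation}\label{est}
\sup_{-1\le\tau\le0}\|a^\e(\tau)-a^\e_{\rm app}(\tau)\|_\tau\le e^{C\sqrt{|\log\e|}}\,\big(d^\e+\e^{1/5}\big).
\end{equation}
\end{theo}

The function $U$ depends neither on the flow nor on the datum. Since $A^2=Z-\frac14Z^{-2}+o(Z^{-2})$ at $+\infty$, part (i) shows that $|U(0,X)|$ is not of the form $c_1A(c_2X+c_3)$. The frozen edge thus differs from the Painlev\'e layer both in width and in shape.

The main application is unconditional.

\begin{theo}\label{release}
Let $V_0=\frac12\sum_{j=1}^3\omega_j^2x_j^2-1$ with $\omega_j>0$, and let $\Psi^\e(0)$ be the nonnegative minimizer of
$$E(\Psi)=\int\frac{\e^2}2|\nabla\Psi|^2+V_0|\Psi|^2+\frac12|\Psi|^4 .$$
The Euler flow which starts at rest with density $(-V_0)_+$ satisfies $(\BA)$, and $d^\e\le C\e^{2/3}$. Extend $\rho$ by zero, and for $y\in\p\Omega_\tau$ set $\mathbf n=\nabla\mu/|\nabla\mu|^2$ at $(\tau,y)$. Then:
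\begin{itemize}
\item for every $\gamma<1/5$, $\ \sup_{-1\le\tau\le0}\|\psi^\e-\sqrt\rho\,e^{i\vp/\e}\|\le C_\gamma\,\e^\gamma$;
\item if $\tau=\tau(\e)$ corresponds to a time $t\ll\e^{-1/5}$ and $l=(\e^2k^5/|\tau|)^{1/3}$, then
$$l^{-1/2}a^\e(\tau,y+lX\mathbf n)-A(X)\to0;$$
\item at $t=+\infty$, with $l=\e^{3/5}k^2$,
$$l^{-1/2}a^\e(0,y+lX\mathbf n)-U(0,X)\to0 .$$
\end{itemize}
The last two limits hold in $L^2_y(\p\Omega_\tau;H^1_X(I))$ for every bounded interval $I$.
\end{theo}

Assumption $(\BA)$ is not restricted to ellipsoids. Take any real analytic $(\mu,\vp)$ near $\overline\Omega_0$ at $\tau=0$, with $\mu$ a defining function of $\Omega_0$. The Cauchy--Kovalevskaya theorem solves \eqref{Euler} on some interval $[-\tau_0,0]$, and $(\tau_0^3\mu,\tau_0\vp)(\tau_0\tau,x)$ satisfies $(\BA)$. We do not treat other dimensions or nonlinearities, and the estimate \eqref{est} is at the $H^1$ level, not pointwise.

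\medskip

The stability proof starts from the idea of Chiron and Rousset \cite{CR} of working directly on the Schr\"odinger equation with a modulated functional. We combine it with the division by a nonvanishing reference state, due to Lassoued and Mironescu \cite{LM}. The resulting identity is related to the relative energy of quantum hydrodynamics \cite{GLT}. Its growth rate is the negative part of the gradient of the reference velocity.

In the layer this gradient has size $1/|\tau|$, which would cost a power of $\e$. The point is that it has a sign: the layer expands everywhere. This follows from an inequality for the Hastings--McLeod function (Lemma \ref{HMlem}), and from an explicit complex solution of the eikonal equation on the vacuum side. The second difficulty is the construction of $U$, which is unbounded in $X$ and has to be solved from $s=-\infty$.

Section \ref{secid} contains the energy identity. The profile $U$ is constructed in Section \ref{secprof}. Estimate \eqref{est} is proved in Section \ref{secstab}, and Theorem \ref{release} in Section \ref{secrel}. The appendix collects the properties of $A$.

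\section{Modulated energy}\label{secid}

We compare a solution $\psi$ with an approximate solution $\psi^a$. Since $\psi^a$ may vanish, derivatives are measured relative to a third function $\psi^0$, which does not.

\begin{lem}\label{ident}
Let $\nu>0$, let $V$, $G$ be smooth real functions, and let $\psi$, $\psi^a$, $\psi^0$ be smooth with $\psi^0\neq0$. Set $w=\psi-\psi^a$, $N=|\psi|^2-|\psi^a|^2$, $\mathcal P=i\p_t+\nu\Delta-V$, and assume that
$$\mathcal P\psi=GN\psi,\qquad \mathcal P\psi^a=R,\qquad \mathcal P\psi^0=K\psi^0 .$$
Define $\hh=\nabla\psi^0/\psi^0$, $u=2\nu\Im\hh$, $\DD=\nabla-\hh$ and
$$\Xi=\DD w,\qquad T=(\nabla+\bar\hh)\cdot\DD\psi^a,\qquad e=\nu|\Xi|^2+\tfrac12GN^2 .$$
Then
\begin{align}
\p_te+\dv\mathcal F={}&-2\nu\,\nabla u:\Re(\Xi\otimes\bar\Xi)+\tfrac12\big(\p_tG+u\cdot\nabla G-G\dv u\big)N^2\notag\\
&-2\nu\Im\big(\bar\Xi\cdot(w\nabla K+\DD R)\big)-2GN\Im\big(\nu\bar wT+\bar\psi^aR\big),\label{id1}
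\end{align}
with $\mathcal F=2\nu^2\sum_j\Im(\bar\Xi_j\nabla\Xi_j)+\frac12GN^2u+2\nu GN\Im(\bar\psi\,\Xi)$, and
\begin{equation}\label{id2}
\p_t|w|^2+\dv\big(|w|^2u+2\nu\Im(\bar w\,\Xi)\big)=2\Im\big(\bar w\,(GN\psi^a-R)\big).
\end{equation}
\end{lem}

\subsection*{Proof of Lemma \ref{ident}}

We have $(\mathcal P-GN)w=GN\psi^a-R$, which gives \eqref{id2}. The matrix $\nabla\hh$ is symmetric, and $\nabla K=i\p_t\hh+\nu\Delta\hh+2\nu(\nabla\hh)\hh-\nabla V$. Commuting $\DD$ with the equation for $w$, we get
$$(\mathcal P-GN)\Xi=-2\nu(\nabla\hh)\Xi+\psi\nabla(GN)-w\nabla K+GN\,\DD\psi^a-\DD R .$$
We multiply by $2\nu\bar\Xi$ and take the imaginary part. The real symmetric matrix $\Re\nabla\hh$, which is the most singular coefficient, drops out. Next, the mass balances for $\psi$ and $\psi^a$ give
$$\p_tN+\dv(Nu)+2\nu\dv\Im\big(\bar\psi\,\Xi+\bar w\,\DD\psi^a\big)=-2\Im(\bar\psi^aR).$$
We multiply this by $GN$ and add the two identities. The terms containing $\Im(\bar\psi\Xi)$ form a divergence, and $\dv(\bar w\,\DD\psi^a)=\bar\Xi\cdot\DD\psi^a+\bar wT$. This yields \eqref{id1}. \qed

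\section{Construction of the layer profile}\label{secprof}

\subsection{WKB expansion at infinity}

We first solve \eqref{model} up to a Schwartz error. On $\HH$ we set $g=|s|$, $Z=g^{1/3}X$ and
$$
\la=(1+s^6+X^2)^{1/6},\qquad r=(X^2+\la^{-2/3})^{1/2},\qquad
\kappa=\begin{cases}1/r&\text{if }X\ge0,\\ (\la r)^{1/2}&\text{if }X\le0.\end{cases}
$$
With $\js=(1+s^2)^{1/2}$, we shall constantly use
$$\la^{-1/3}\le r\lesssim\la^3,\qquad r\simeq|X|+\js^{-1/3},\qquad r\kappa\ge1 .$$
Let $\BD_j=\{X\ge0\}\cup\{g\ge2,\ Z\ge-j\log g\}$ and $\BD=\BD_1$. For a weight $m$ we write
\begin{itemize}
\item $F=O_*(m)$ if $|\p_s^j\p_X^lF|\le C_{jl}\,m\,\js^{-j}r^{-l}$ for all $j,l$;
\item $F\in[m]$ (on $\BD$ or $\BD_2$) if $|\p_s^j\p_X^lF|\le C_{jl\gamma}\,m\,\la^{\gamma-j}r^{-l}$ for all $j,l$ and all $\gamma>0$.
\end{itemize}
An exponent $-\infty$ means that the bound holds for every negative exponent. Only large $\la$ matters here, so formulas are understood outside a compact set, and functions are continued smoothly inside it.

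Let $h=A'/A$, $W=h^2-h'$ and $\Phi(Z)=-\int_Z^\infty W$. The adiabatic approximation of $\log U$ is $\La_{ad}=\Theta_{ad}+iS_{ad}$, where
$$\Theta_{ad}=\log\big(g^{-1/6}A(Z)\big),\qquad S_{ad}=-\tfrac16\,g^{-5/3}\Phi(Z).$$
Fix a smooth function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. With $\chi_1=\chi(X/g^3)$, set
$$\Theta_0=\chi_1\Theta_{ad}+\tfrac12(1-\chi_1)\log X,\qquad S_0=\chi_1S_{ad}.$$
For $\La=\Theta+iS$ and $\varrho=e^{2\Theta}$, the error made by $e^\La$ in \eqref{model} is $\BR\,e^\La$, where
\begin{gather*}
\BR=i\La_s+\La_{XX}+\La_X^2-g(\varrho-X)=-\BR_1+i\BR_2,\\
\BR_1=S_s+S_X^2+g(\varrho-X)-\Theta_{XX}-\Theta_X^2,\qquad \BR_2=\Theta_s+2\Theta_XS_X+S_{XX}.
\end{gather*}

\begin{lem}\label{WKB}
There is a smooth function $\La=\Theta+iS$ on $\HH$ with the following properties.
\begin{itemize}
\item[\rm(a)] $\La_X=O_*(\kappa)$, $\js\La_s=O_*(r\kappa)$ and $S=O_*(r^2/\la)$. Moreover $\varrho\lesssim r$, $\varrho\simeq r$ for $X\ge0$, and $\Theta_X\gtrsim\kappa$ outside a compact set.
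\item[\rm(b)] $S_{XX}\ge-C\la^{-3/2}$ and $\BR=O_*(\la^{-3/2}r\kappa)$.
\item[\rm(c)] On $\BD$, we have $\BR=O_*(\la^{-\infty})$ and $S\in[\la^{-2}r^{-1}]$, and both $\Theta-\Theta_0$ and $X\Theta_X-\frac12-3s\Theta_s$ belong to $[\la^{-4}r^{-2}]$.
\item[\rm(d)] Outside $\BD$, $e^\La=O_*(\la^{-\infty})$.
\end{itemize}
\end{lem}

\subsection*{Proof of Lemma \ref{WKB}}

In Steps 1--4 we work on $\BD_2$, where powers of $Z_-$ are absorbed by the factor $\la^\gamma$. We correct the error alternately in the layer and in the bulk, as is customary in geometric singular analysis (see \cite{Gr}).

\medskip\noindent{\bf Step 1: the first error.} Set
$$\BX=[\la^{-5}]\times[\la^{-4}r^{-2}],\qquad \BY=[\la^{-3}r^{-1}]\times[\la^{-5}r^{-2}].$$
By \eqref{PII} and \eqref{Weq}, $\La_{ad}$ has errors $\BR_1=\p_sS_{ad}+(\p_XS_{ad})^2$ and $\BR_2=0$. By \eqref{asy}, $S_0\in[\la^{-2}r^{-1}]$. In the region $X\ge g^3$ we have $r\simeq\la^3$ and $\Theta_0-\frac12\log X\in[\la^{-10}]$. Hence the error $(\BR_1,\BR_2)$ of $(S_0,\Theta_0)$ belongs to $\BY$.

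The linearization of $(\BR_1,\BR_2)$ at $(S_0,\Theta_0)$ is
$$\BL(\sigma,\vt)=\big(D_0\sigma+2ge^{2\Theta_0}\vt-\Delta_0\vt,\ \ D_0\vt+\Delta_0\sigma\big),$$
where $D_0=\p_s+2(\p_XS_0)\p_X$ and $\Delta_0=\p_X^2+2(\p_X\Theta_0)\p_X$. The operators $D_0$, $\Delta_0$ and $ge^{2\Theta_0}$ multiply the weight of a class by $\la^{-1}$, $r^{-2}$ and $\la r$ respectively. So $\BL$ maps $\BX$ to $\BY$. We claim that, for $q\ge0$,
\begin{equation}\label{claim}
\forall F\in\la^{-q}\BY,\quad\exists(\sigma,\vt)\in\la^{-q}\BX,\qquad \BL(\sigma,\vt)-F\in\la^{-q-10/3}\BY .
\end{equation}

\medskip\noindent{\bf Step 2: the inner problem.} Let $\xi=r/\la^3$ and suppose that $F=(F_1,F_2)\in\la^{-q}\xi^j\BY$, with $j\ge0$. For $X\le g^3$ we have
$$\Delta_0=g^{2/3}\Delta_A,\qquad 2ge^{2\Theta_0}-\Delta_0=g^{2/3}(2A^2-\Delta_A),\qquad \Delta_A\equiv\p_Z^2+2h\p_Z .$$
For $X\le2g^3$ we have $\la\simeq g$ and $r\simeq g^{-1/3}\langle Z\rangle$, and the classes are described equally well by the vector fields $g\p_g$ (at fixed $Z$) and $\langle Z\rangle\p_Z$. With the inverses of Lemma \ref{HMlem}, which do not depend on $g$, we put
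$$\vt=g^{-2/3}(2A^2-\Delta_A)^{-1}(\chi_1F_1),\qquad\sigma=g^{-2/3}\Delta_A^{-1}\big(\chi_1(F_2-D_0\vt)\big).$$
Here the sources are first extended to all $Z$ by Seeley's extension in the variable $Z+2\log g$. These two operations multiply the weight by $(\la r)^{-1}$ and $r^2$ respectively. Thus $\chi_1(\sigma,\vt)\in\la^{-q}\xi^j\BX$.

For $X\le g^3$ the new error is $(D_0\sigma,0)$, and $[\la^{-6}]=\xi[\la^{-3}r^{-1}]$. Elsewhere $\xi\simeq1$. So the new error belongs to $\la^{-q}\xi^{j+1}\BY$. We iterate, and sum the corrections by Borel's procedure with cut-offs $\chi(\xi/c_j)$, $c_j\to0$. This reduces \eqref{claim} to the case where $F\in\la^{-q}\xi^j\BY$ for all $j$.

\medskip\noindent{\bf Step 3: the outer problem.} For $X>0$ we solve
\begin{equation}\label{outer}
\sigma_s+2gX\vt=F_1,\qquad \vt_s+\sigma_{XX}+\sigma_X/X=F_2 .
\end{equation}
Write $X=|y|^2/2$ with $y\in\R^2$, $n=2X\vt$ and $F_3=2XF_2$. We obtain the Tricomi system
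$$\sigma_s+gn=F_1,\qquad n_s+\Delta_y\sigma=F_3 .$$
Say that $f$ has order $m$ if $|\p_s^j\p_y^\beta f|\lesssim\la^{m-j-3|\beta|/2}$ for all $j,\beta$. For radial $f$ this is equivalent to $|\p_s^j\p_X^lf|\lesssim\la^{m-j-3l}$ on $X\ge0$, by scaling and Whitney's theorem on even functions. By the reduction of Step 2, $F_1$ has order $-p$ and $F_3$ has order $-p-2$, for every $p\in(5,q+6)$.

For the homogeneous system, the energy $\|\nabla\sigma\|^2+g\|n\|^2$ is nonincreasing. Solving from $s=-\infty$ and commuting with $\p_y^\beta$, we get a radial solution with
$$\|\nabla\p^\beta\sigma\|+g^{1/2}\|\p^\beta n\|\lesssim\int_{-\infty}^s\big(\|\nabla\p^\beta F_1\|+g^{1/2}\|\p^\beta F_3\|\big)\lesssim\js^{1-p-3|\beta|/2}.$$
We now use $\|f\|_\infty^2\lesssim\|f\|\,\|\nabla^2f\|$ and $\sigma=\int_{-\infty}^s(F_1-gn)$. For $g\ge1$ this gives
\begin{equation}\label{tric}
|\p^\beta n|\lesssim g^{-1-p-3|\beta|/2},\qquad|\p^\beta\sigma|\lesssim g^{1-p-3|\beta|/2}.
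\end{equation}
Near a point where $|y|=10g_0^{3/2}$ with $g_0\ge\max(g,1)$, we start instead from the time $-g_0$, and rescale $s$ by $g_0$ and $y$ by $g_0^{3/2}$. By finite speed of propagation, only a region where $\la\simeq g_0$ matters. The energy estimate bounds all the $y$-derivatives of $\nabla\sigma$ up to $s=0$, and integrating the two equations bounds those of $n$ and $\sigma$. So \eqref{tric} holds everywhere with $\la$ in place of $g$. The time derivatives are given by the equations. Hence $\sigma$ has order $1-p$ and $n$ has order $-1-p$.

We extend $\sigma$ to $X<0$ with the same bounds, and take $\vt=(1-\chi(\la^{1/3}X))\,n/(2X)$. Then $(\sigma,\vt)\in\la^{-q}\BX$, and each term of $\BL(\sigma,\vt)$ belongs to $\la^{-q}\xi\BY$. Where $\la^{1/3}X\le2$ we have $\xi\in[\la^{-10/3}]$, so \eqref{claim} holds there. Elsewhere, $\BL$ differs from the operator in \eqref{outer} by terms of relative size $[\la^{-1}r^{-3}]$, by \eqref{asy}. Since $\xi\la^{-1}r^{-3}\le\la^{-10/3}$, this proves \eqref{claim}.

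\medskip\noindent{\bf Step 4: iteration.} The nonlinear terms in $(\BR_1,\BR_2)$ are multiples of $\sigma_X^2$, $\vt_X^2$, $\sigma_X\vt_X$ and $ge^{2\Theta_0}(e^{2\vt}-1-2\vt)$. If $(\sigma,\vt)\in\BX$ is changed by an element of $\la^{-q}\BX$, they change by an element of $\la^{-q-10/3}\BY$, because $\la^{-4}r^{-2}\le\la^{-10/3}$. So each use of \eqref{claim} improves the error by a factor $\la^{-10/3}$. A second Borel summation gives $(S,\Theta)$ on $\BD_2$ with
$$(S-S_0,\Theta-\Theta_0)\in\BX,\qquad\BR=O_*(\la^{-\infty}).$$
The expression $X\Theta_X-\frac12-3s\Theta_s$ vanishes for $\Theta_{ad}$ and for $\frac12\log X$, so (c) follows. On $\BD_2$, (a) follows from \eqref{asy}. So does (b), in view of the inequality of Lemma \ref{HMlem}:
\begin{equation}\label{sign}
\p_X^2S_{ad}=-W'(Z)/(6g)\ge0 .
\end{equation}

\medskip\noindent{\bf Step 5: the vacuum side.} For $X<0$ we multiply $\La-\La_{ad}$ by $\chi(-Z/\log g)$. This changes nothing on $\BD$, and creates an error $\BR\in[\la^{-3}r^{-1}]$ on $\BD_2\setminus\BD$. We keep $\La=\La_{ad}$ from there down to $X=-g^{4/3}$. In the range $-2g^{4/3}\le X\le0$, the error of $\La_{ad}$ satisfies
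$$\BR_X=O_*(r/g^2)=O_*(\la^{-11/6}\kappa).$$

Further out we use a solution of the eikonal equation. For $X<0$, the equation $gy^2+\frac23y^3=X$ has exactly one real root, and this root is smaller than the sum $-3g/2$ of the three roots. So there is a root $y(s,X)$ with $\Im y<0<\Re y$. Set $p=gy+\frac12y^2$. Implicit differentiation gives $p_X=1/(2y)$ and $p_s=-y/2$. Hence
$$p_s+2pp_X=g,\qquad \Re p_X>0,\qquad \Im p=(g+\Re y)\Im y<0 .$$
The function $p$ is smooth for $X<0$, $g\ge0$, and homogeneous of degree $2$ in $(g,|X|^{1/3})$. For small $|X|/g^3$, the quotient $p/g^2$ is analytic in $(|X|/g^3)^{1/2}$, and
$$ip=(g|X|)^{1/2}+\frac{iX}{6g}+O_*\big(|X|^{3/2}g^{-5/2}\big).$$
Therefore $p=O_*(\kappa)$, $-\Im p\simeq\kappa$ and $\Re p=O_*(r/\la)$ for $X\le-g^{4/3}$. By \eqref{asy}, $\p_X\La_{ad}-ip=O_*(g^{-1/2})$ when $|X|\simeq g^{4/3}$. We define $\La$ for $X\le-g^{4/3}$ by integrating
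$$\La_X=ip+\chi(-X/g^{4/3})\,(\p_X\La_{ad}-ip).$$
In this region $S_{XX}\ge-C\la^{-11/6}$. Moreover $\Theta_X\gtrsim\kappa$, so that $\Theta\le C-c\,r\kappa$ for all $X\le0$. Outside $\BD$ we have $r\kappa\gtrsim(\log\la)^{3/2}$, and (d) follows. Finally,
$$\BR_X=i\La_{Xs}+\La_{XXX}+2\La_X\La_{XX}+g-g\varrho_X$$
equals $ip_{XX}-g\varrho_X$, plus $O_*(g^{-11/6}\kappa)$ in the gluing zone. Hence $\BR_X=O_*(\la^{-11/6}\kappa)$ for all $X\le0$. The bounds on $\BR$, $S$ and $\La_s$ follow by integration in $X$. \qed

\subsection{Hardy inequalities}

We set $U^\sharp=e^\La$. If $w=U^\sharp v$, then $w_X-\La_Xw=U^\sharp v_X$.

\begin{lem}\label{hardy}
Uniformly in $s\le0$ and $X_0<0$,
\begin{equation}\label{h1}
\int_{X_0}^0\kappa^2\varrho\,|v-v(0)|^2\,dX\lesssim\int_{X_0}^0\varrho\,|v_X|^2\,dX,\qquad\int_{-\infty}^0\kappa^2\varrho\,dX\lesssim1 .
\end{equation}
For $m\ge1$ and $w$ in the Schwartz class,
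\begin{equation}\label{h2}
\|\jX^m\kappa w\|\lesssim\|\jX^m(w_X-\La_Xw)\|+\js^C\|\jX^{-1/2}w\| .
\end{equation}
\end{lem}

\noindent{\it Proof.} For $X\le0$, let $f(X)=\int_{-\infty}^X\kappa^2\varrho$. Where $r\kappa$ is large, $\p_X(\kappa\varrho)\gtrsim\kappa^2\varrho$ by Lemma \ref{WKB}(a). The remaining interval has length $O(1/\kappa)$, and $\kappa$ and $\varrho$ vary there by bounded factors. So $f\lesssim\kappa\varrho$, and in particular $f(0)\lesssim1$. If $v(0)=0$, an integration by parts gives $\int_{X_0}^0f'|v|^2\le2\int_{X_0}^0f|v||v_X|$, and \eqref{h1} follows.

For \eqref{h2} we use the identity, valid for real $f$,
$$\int(2f\Theta_X+f_X)|w|^2=-2\int f\Re\big(\bar w(w_X-\La_Xw)\big).$$
We take $f=\jX^{2m}\kappa$, cut off to $|X|\ge X_1$ with $X_1$ large and fixed. Away from the cut-off, $f_X\ge0$ for $X>0$, and $|f_X|\lesssim f/|X|\ll f\kappa$ for $X<0$. Thus $2f\Theta_X+f_X\gtrsim f\kappa$ there, and we conclude by the Cauchy--Schwarz inequality. \qed

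\subsection{The exact profile}

\begin{theo}\label{exact}
There is $U^\flat$ in the Schwartz class of $\HH$ such that $U=U^\sharp+U^\flat$ solves \eqref{model}.
\end{theo}

Part (i) of Theorem \ref{main} follows from this, Lemma \ref{WKB}(c),(d) and \eqref{asy}. For instance, at $s=0$ we have $\Theta_0=\frac12\log X$ for large $X$, so that $|U|^2-X=O(X^{-7/3+\gamma})$ for all $\gamma>0$.

\subsection*{Proof of Theorem \ref{exact}}

Set $V=g(\varrho-X)$ and $R=\BR U^\sharp$. By Lemma \ref{WKB}, $R$ is a Schwartz function on $\HH$. For $n\ge1$, let $G=g\langle X/n\rangle^{-2}$ and consider
\begin{equation}\label{trunc}
iw_s+w_{XX}=Vw+GN\psi-R,\qquad w(-n)=0,
\end{equation}
where $\psi=U^\sharp+w$ and $N=|\psi|^2-\varrho$. The real potential $V$ has bounded $X$-derivatives, and $GN\psi$ is a polynomial in $(w,\bar w)$ with smooth bounded coefficients. So \eqref{trunc} is locally well posed in the Schwartz class.

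We prove that every Schwartz seminorm of $w(s)$ is $O(\js^{-\infty})$, uniformly in $n$. The solution then exists on $[-n,0]$, its time derivatives are estimated by the equation, and a subsequence converges to the required $U^\flat$.

We apply Lemma \ref{ident} with $\nu=1$ and $\psi^a=\psi^0=U^\sharp$, so that $K=\BR$, $T=0$ and $u=2S_X$. Note that $G_s\le0$ and that, with $\p=\p_X$,
$$
|u_X|+\frac{|u|}{\jX}\lesssim\frac1{\js},\quad|\p^jG|\lesssim\frac G{\jX^{j}},\quad|\p^jU^\sharp|\lesssim\js^{C}\jX^{1/2-j},\quad|\p^jV|\lesssim\js^{C}\jX^{1-j}.
$$
We also use that $f'\le C\js^{-1}f+O(\js^{-\infty})$ and $f(-n)=0$ imply $f\le O(\js^{-\infty})$.

\medskip\noindent{\bf Energy estimate.} Let $b_0=\|\jX^{-1/2}w\|$ and $v=w/U^\sharp$. Then $|v(0)|\lesssim\js^C(\|\Xi\|+b_0)$. By \eqref{h1} and Lemma \ref{WKB}(b)--(d),
$$\|w\BR_X\|\lesssim\js^{-1}\|\Xi\|+O(\js^{-\infty})\,b_0 .$$
From \eqref{id2} and $\varrho\lesssim\jX$ we get
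$$\frac d{ds}b_0^2\lesssim\js^{-1}b_0^2+\js^{1/2}\,b_0\Big(\int e\Big)^{1/2}+O(\js^{-\infty}).$$
Together with \eqref{id1}, this shows that $f=\int e+\js^{-3}b_0^2$ satisfies the above differential inequality. Using \eqref{h1} again, we obtain
$$b\equiv\|w_X\|+b_0+\Big(\int e\Big)^{1/2}=O(\js^{-\infty}),\qquad|w|\lesssim b\,\jX^{1/2}.$$

For $m\ge2$ we now set
$$I=\int\jX^{2m}e,\qquad J=\|\p^{m+1}w\|^2+\frac12\int G|\p^mN|^2,\qquad P=b+\|\p^mw_X\|+\|\jX^mw_X\| .$$
By \eqref{h2}, $\|\jX^mw_X\|+\|\jX^m\kappa w\|\lesssim I^{1/2}+\js^Cb$. In particular $P^2\lesssim1+I+J$.

\medskip\noindent{\bf Estimate for $I$.} With the weight $\jX^{2m}$, the right-hand side of \eqref{id1} contributes at most $C\js^{-1}I+O(\js^{-\infty})$. So does the part $\frac12GN^2u$ of the flux. The part $2GN\Im(\bar\psi\Xi)$ contributes at most $C\js^{1/2}\int\jX^{2m-1/2}e$. This has the same bound, as one sees by splitting the integral at $|X|$ equal to a large power of $\js$.

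The last part of the flux contributes at most $CI^{1/2}\|\jX^{m-1}\Xi_X\|$, where $\Xi_X=w_{XX}-\p(\La_Xw)$. Since $\kappa\lesssim\js^C\jX^{2/3}$, the term $\p(\La_Xw)$ is handled by the same splitting. By interpolation,
$$\|\jX^{m-1}w_{XX}\|\lesssim\js^{-1}\|\jX^mw_X\|+\js^C\big(\|\p^mw_X\|+b\big).$$
Hence, for some $C_1$,
\begin{equation}\label{eI}
I'\le C\js^{-1}I+C\js^{C_1}J+O(\js^{-\infty}).
\end{equation}

\medskip\noindent{\bf Estimate for $J$.} We differentiate \eqref{trunc} and
$$N_s=-2\,\p\Im\big(\bar\psi\psi_X-\overline{U^\sharp}U^\sharp_X\big)-2\Im\big(\overline{U^\sharp}R\big).$$
The term $(V+GN)\p^{m+1}w$ does not contribute to $J'$. After one integration by parts, the two terms $\pm2\int G\,\p^{m+1}N\,\Im(\bar\psi\,\p^{m+1}w)$ cancel. The term with $G_s$ is nonpositive, and the terms with $R$ are $O(\js^{-\infty})J^{1/2}$. For the rest we use the standard inequalities, for $0\le l\le m-1$,
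$$
\|\p^lw_X\|\lesssim b\,(P/b)^{l/m},\qquad\|\jX^{1/2}\p^lw_X\|+\|\p^lw_X\|_\infty\lesssim b\,(P/b)^{(l+1/2)/m}.
$$
They bound the commutator with $V$ by $\js^Cb^{1/m}P^{2-1/m}$. All other terms have the form
$$\int\p^{j_0}G\ \prod_{i=1}^4\p^{j_i}f_i,\qquad j_0+\dots+j_4=2m+2,$$
where each $f_i$ is $U^\sharp$ or $w$, up to conjugation. At least two factors are $w$. None of them carries more than $m+1$ derivatives, and at most one carries $m+1$. Let $\ell$ be the number of differentiated factors $w$. The other $f_i$ are $O(\jX^{1/2})$, and each derivative on $G$ or $U^\sharp$ gains $\jX^{-1}$. Up to a factor $\js^C$, we find the following bounds.
\begin{itemize}
\item If $\ell\le1$, at least $m+1$ derivatives fall on $G$ or $U^\sharp$ (all of them if $\ell=0$), and the term is $\lesssim bP$.
\item If $\ell=2$, at least one derivative falls on $G$ or $U^\sharp$, and the term is $\lesssim b^{1/m}P^{2-1/m}$.
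\item If $\ell=3$, there is a weight $\jX^{1/2}$ and at most $2m-1$ derivatives on three factors $w_X$. The term is $\lesssim bP^2$.
\item If $\ell=4$, there are at most $2m-2$ derivatives on four factors $w_X$. The term is $\lesssim b^2P^2$.
\end{itemize}
Thus $J'\le O(\js^{-\infty})(1+I+J)$. With \eqref{eI}, the function $f=J+\js^{-C_1-1}I$ satisfies our differential inequality, and $I+J=O(\js^{-\infty})$. Since $m$ is arbitrary, the proof is complete. \qed

\section{Nonlinear stability}\label{secstab}

This section proves \eqref{est}. By continuous dependence in $H^1$, we may assume that $\psi^\e$ is in the Schwartz class.

\subsection{The approximate solution}

Set $z=\mu/k^2$, $s=k\tau/\eta$, $X=z/\eta^3$. Functions and regions of $\HH$ are viewed through this map. With $\bar s=\langle\tau/\eta\rangle$ and $\kappa_\e=\eta^{-3}\kappa$, we have
$$\js\simeq\bar s,\qquad\la\lesssim1/\eta,\qquad\eta^3r\simeq|\mu|+\delta(\tau),\qquad\kappa_\e\gtrsim(|\mu|+\delta(\tau))^{-1}\gtrsim1 .$$
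The notations $O_*(m)$ and $[m]$ now allow a smooth dependence on the slow variables $(\tau,x)$, uniformly in $\e$. If $F=O_*(m)$, then $|\nabla F|\lesssim\eta^{-3}m/r$.

Let $D=\p_\tau+\nabla\vp\cdot\nabla$. On $\p\Omega_\tau$ we have $Dz=0$ and $|\nabla z|^2=2k$. So the functions
$$\alpha=\frac{Dz}z,\qquad\beta=\frac{Dk}k,\qquad c=\frac{3\alpha+\beta}k,\qquad c_0=\frac{|\nabla z|^2-2k}z$$
are smooth and bounded. By \eqref{Euler}, the smooth functions
$$e_0=\p_\tau\vp+\tfrac12|\nabla\vp|^2+|\tau|\mu,\qquad e_1=\beta+\tfrac12(\alpha+\Delta\vp)$$
vanish for $z\ge0$. We introduce the phase correction $\Pi=\eta\,c\,s\,S(s,X)$. It carries the flux of mass needed to follow the slow deformation of the layer. For a profile $F(s,X)$ we set
$$\{F\}=\eta^{3/2}k\,F\,e^{i\vp/\e+i\Pi},\qquad\psi^0=\{U^\sharp\},\qquad\psi^a=\chi_0\{U\}.$$
We shall use Lemma \ref{ident} with $\psi=\psi^\e$, $\nu=\e/2$, $G=|\tau|/\e$ and $V=G|\psi^a|^2$.

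\begin{lem}\label{errors}
The functions $\psi^a$ and $u$ are uniformly bounded, $|\hh-i\nabla\vp/\e|\lesssim\kappa_\e$, and
\begin{gather}
\nabla u\ge-C\big(1+\eta^{-1}\bar s^{-3/2}\big)\,{\rm Id},\label{r1}\\
|\nabla K|+|\tau|^{1/2}|T|\lesssim\big(\eta^{-1}\la^{-3/2}+\mathbf 1_{\BD^c}\big)\kappa_\e,\label{r2}\\
\|\DD R\|+\|\kappa_\e R\|+\e^{-1}|\tau|^{1/2}\big\|\Im(\bar\psi^aR)\big\|\lesssim\bar s^{-3/2}.\label{r3}
\end{gather}
\end{lem}

\subsection*{Proof of Lemma \ref{errors}}

On functions of $(\tau,x;s,X)$ we have $\nabla=\eta^{-3}\nabla z\,\p_X+\nabla'$, where $\nabla'=\nabla_x+(\nabla\log k)\,s\p_s$. The first assertions follow from Lemma \ref{WKB}(a). Since $u=\nabla\vp+\e\nabla(S+\Pi)$ and $S=O_*(r^2/\la)$,
$$\nabla u=\eta^{-1}S_{XX}\,\nabla z\otimes\nabla z+O(1),$$
and Lemma \ref{WKB}(b) gives \eqref{r1}.

Next, $DF=\frac k\eta F_s+\beta sF_s+\alpha XF_X$ for a profile $F$, and $\frac\e2\Delta=\frac k\eta\p_X^2+\mathcal J$, where
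$$\mathcal J=\frac{\eta^2}2\big(c_0X\p_X^2+\Delta z\,\p_X+2\nabla z\cdot\nabla'\p_X\big)+\frac{\eta^5}2\,\nabla'\cdot\nabla' .$$
Consequently
\begin{equation}\label{conj}
\Big(i\p_\tau+\frac\e2\Delta-G\mu\Big)\{F\}=\frac k\e\,\eta^4\,\{iF_s+F_{XX}\}+\{\mathbb GF\},\qquad G\big(|\{F\}|^2-\mu\big)=\frac k\e\,\eta^4\,g\,(|F|^2-X),
\end{equation}
where $\eta^4/\e=1/\eta$ and $\mathbb G$ is the linear operator
\begin{align*}
\mathbb GF={}&\Big(-\frac{e_0}\e+ie_1-D\Pi\Big)F+i\alpha\Big(XF_X-\frac F2\Big)+i\beta sF_s\\
&+\frac k\eta\Big(2i\Pi_XF_X+(i\Pi_{XX}-\Pi_X^2)F\Big)+k^{-1}e^{-i\Pi}\mathcal J\big(ke^{i\Pi}F\big).
\end{align*}
Let $\BG=\mathbb GU^\sharp/U^\sharp$. We claim that
\begin{equation}\label{Gest}
\BG=O_*(r\kappa)\ \text{ everywhere},\qquad\BG\in[\la^{-2}r^{-1}]\ \text{ and }\ \Im\BG\in[\la^{-4}r^{-2}]\ \text{ on }\BD .
\end{equation}

The terms $e_0/\e$ and $e_1$ are $O(\e^\infty)$ on $\BD$. For $X\le0$, we write $e_0$ as $z^2$ times a smooth function, which gives $e_0/\e=O_*(\eta r^2)=O_*(r\kappa)$.

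The contribution of $\mathcal J$ is $O_*(\eta^2r\kappa^2)$, and $\eta^2\kappa\lesssim1$. On $\BD$ it belongs to $[\eta^2r^{-1}]$. Each term of its imaginary part contains $S$ or a derivative of $S$, so this part belongs to $[\eta^2\la^{-2}r^{-2}]$. As $\eta\lesssim1/\la$, these bounds agree with \eqref{Gest}.

The remaining terms are $O_*(r\kappa)$ by Lemma \ref{WKB}(a). Their real part is
$$-D\Pi-\alpha XS_X-\beta sS_s-kcs\,(2+\eta cs)S_X^2 .$$
By the choice of $c$, their imaginary part is
$$\alpha\big(X\Theta_X-\tfrac12\big)+\beta s\Theta_s+kcs\,(S_{XX}+2S_X\Theta_X)=\alpha\big(X\Theta_X-\tfrac12-3s\Theta_s\big)+kcs\,\BR_2 .$$
So \eqref{Gest} follows from Lemma \ref{WKB}(c).

Where $\chi_0\ne1$ we have $\la\simeq1/\eta$, and $U^\sharp$ and $U^\flat$ are both $O_*(\la^{-\infty})$. Hence \eqref{conj} and Theorem \ref{exact} give
\begin{gather*}
K=\frac k\eta\big(\BR+O_*(\la^{-\infty})\big)+\BG,\qquad R=\chi_0\,\BG\,\psi^0+\{O_*(\la^{-\infty})\},\\
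\psi^a-\psi^0=\{O_*(\la^{-\infty})\},
\end{gather*}
and $R$ is supported in a fixed compact set. Both $\DD$ and $\nabla+\bar\hh$ remove the derivative of the factor $e^{i\vp/\e+i\Pi}$. Since $\DD\psi^0=0$, we get $|T|\lesssim\eta^{3/2-6}\la^{-\infty}$. Now \eqref{r2} follows from $|\tau|\lesssim\eta\la$, Lemma \ref{WKB}(b) and \eqref{Gest}.

Finally, let $F_1$ and $F_2$ be $O_*(\la^C)$, with $F_1\in[\la^{-2}r^{-1}]$ and $F_2\in[\la^{-4}r^{-2}]$ on $\BD$. We use $|\psi^0|^2\lesssim\eta^3r$, $dz=\eta^3dX$ and Lemma \ref{WKB}(d). On a fixed compact set, and with $\gamma$ small, we obtain
\begin{equation}\label{ints}
\begin{aligned}
\|\psi^0\nabla F_1\|^2+\|\kappa_\e\psi^0F_1\|^2&\lesssim\int\la^{-4+\gamma}r^{-3}\,dX\lesssim\bar s^{-3},\\
\e^{-2}|\tau|\,\big\||\psi^0|^2F_2\big\|^2&\lesssim\bar s\int\la^{-8+\gamma}r^{-2}\,dX\lesssim\bar s^{-3}.
\end{aligned}
\end{equation}
We take $F_1=\BG$ and $F_2=\Im\BG$. The terms $O_*(\la^{-\infty})$ come with the same powers of $\eta$ and contribute $O(\bar s^{-\infty})$. This proves \eqref{r3}. \qed

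\subsection{Proof of Theorem \ref{main}}

Fix $z_0>0$ so small that $\{|z|\le z_0\}$ is a collar of $\p\Omega_\tau$ in which $k$, and hence $s$, is constant along the normals. Let $\zeta(z)\ge0$ be smooth, equal to $1$ for $z\le-z_0$ and to $0$ for $z\ge-z_0/2$. With $w=\psi^\e-\psi^a$ and $L=|\log\e|$, our functional is
$$\BE=\|\Xi\|^2+\frac{|\tau|}{\e^2}\|N\|^2+\|w\|^2+\frac1{\e^2}\int\zeta|w|^2 .$$
The first two terms are $\frac2\e\int e$. We first check that
\begin{equation}\label{h3}
\begin{gathered}
\|\kappa_\e w\|^2\lesssim L^2\BE,\qquad\|\la^{-1/4}\kappa_\e w\|^2\lesssim L\BE,\\
\|\mathbf 1_{\BD^c}\kappa_\e w\|^2\lesssim(1+L\bar s^{-4})\BE .
\end{gathered}
\end{equation}
Outside the collar this is clear, since $\kappa_\e\simeq1$ for $z\ge z_0$ and $\kappa_\e\simeq1/\e$ for $z\le-z_0/2$. In the collar, write $w=\psi^0v$. Along each normal,
$$\kappa_\e^2|w|^2\,dz\simeq\kappa^2\varrho|v|^2\,dX,\qquad\varrho|v_X|^2\,dX\lesssim|\Xi|^2\,dz .$$
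For $0\le z\le z_0$ we have $\varrho\simeq r$ and $\int dX/r\lesssim L$. Therefore
$$\sup_{0\le z\le z_0}|v|^2\lesssim L\int_0^{z_0}\big(|\Xi|^2+|w|^2\big)dz .$$
Since $\kappa^2\varrho\simeq1/r$ and $\int\la^{-1/2}r^{-1}dX\lesssim1$, this gives \eqref{h3} for $z\ge0$. For $z\le0$ we use \eqref{h1}, the bound just obtained for $v(0)$, and $\int_{\BD^c}\kappa^2\varrho\,dX=O(\bar s^{-\infty})$.

Now let
$$\theta(\tau)=1+L^{1/2}\eta^{-1}\bar s^{-5/4},\qquad\text{so that}\qquad\int_{-1}^0\theta\,d\tau\lesssim L^{1/2}.$$
We integrate \eqref{id1} over $\R^3$ and multiply by $2/\e$. By \eqref{r1} and $\p_\tau G\le0$, the first line contributes at most $C\theta\BE$. By \eqref{r2} and \eqref{h3},
$$\|w\nabla K\|+|\tau|^{1/2}\|wT\|\lesssim\theta\,\BE^{1/2},$$
so the terms with $K$ and $T$ also contribute $O(\theta\BE)$. By \eqref{r3}, those with $R$ contribute $O(\bar s^{-3/2}\BE^{1/2})$. From \eqref{id2} we get
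$$\frac d{d\tau}\|w\|^2\lesssim\BE+\bar s^{-3/2}\BE^{1/2}.$$
As $\psi^a$ and $R$ are $O(\e^\infty)$ on the support of $\zeta$, \eqref{id2} and \eqref{h3} also give
$$\frac d{d\tau}\,\frac1{\e^2}\int\zeta|w|^2\lesssim\|\mathbf 1_{\BD^c}\kappa_\e w\|^2+\BE+O(\e^\infty)\,\BE^{1/2}\lesssim\theta\BE+\bar s^{-3/2}\BE^{1/2}.$$
Altogether $\BE'\lesssim\theta\BE+\bar s^{-3/2}\BE^{1/2}$. Since $\int\bar s^{-3/2}d\tau\lesssim\eta$, Gronwall's lemma yields
\begin{equation}\label{gron}
\sup_{-1\le\tau\le0}\BE^{1/2}\le e^{C\sqrt L}\big(\BE(-1)^{1/2}+\eta\big).
\end{equation}

It remains to compare $\BE$ with the quantities in the statement. By Lemma \ref{errors} and \eqref{h3},
$$\|we^{-i\vp/\e}\|_\tau\lesssim\|\Xi\|+\|\kappa_\e w\|\lesssim L\,\BE^{1/2}.$$
Moreover $\psi^ae^{-i\vp/\e}=a^\e_{\rm app}e^{i\Pi}$. Applying \eqref{ints} with $F_1=\Pi/(\eta\bar s)$ gives $\|a^\e_{\rm app}(e^{i\Pi}-1)\|_\tau\lesssim\eta$.

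At $\tau=-1$ we have $g\simeq\la\simeq1/\eta$ and $a_P^\e=\chi_0\eta^{3/2}k\,e^{\Theta_{ad}}$. On $\BD$, Lemma \ref{WKB}(c) shows that $a^\e_P=\psi^0e^{-i\vp/\e+F}$ with $F\in[\la^{-2}r^{-1}]$ and $\Re F\in[\la^{-4}r^{-2}]$. Outside $\BD$ both functions are $O(\e^\infty)$. We also have
$$\kappa_\e\simeq(|\mu|+\delta)^{-1}+\e^{-1}\mu_-^{1/2}\qquad\text{at }\tau=-1 .$$
So \eqref{ints} and the triangle inequality give $\BE(-1)^{1/2}\lesssim d^\e+\eta^{3/2}$. Inserting this in \eqref{gron} proves \eqref{est}. \qed

\section{Release from a harmonic trap}\label{secrel}

We now prove Theorem \ref{release}.

\medskip\noindent{\bf The flow.} In the variables $(\tau,x)$, the scaling solution of \cite{CD,KSS} reads
$$\rho=\frac1{\ell_1\ell_2\ell_3}\Big(1-\sum_j\frac{\omega_j^2x_j^2}{2\ell_j^2}\Big),\qquad\vp=\sum_j\frac{\ell_j'}{2\ell_j}x_j^2-\int_{-1}^\tau\frac{|\tau'|\,d\tau'}{\ell_1\ell_2\ell_3},$$
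where
$$\ell_j''=\frac{|\tau|\,\omega_j^2}{\ell_j\,\ell_1\ell_2\ell_3},\qquad\ell_j(-1)=1,\qquad\ell_j'(-1)=-1 .$$
The function $\ell_j-|\tau|$ is strictly convex, and vanishes with its derivative at $\tau=-1$. Hence the $\ell_j$ stay away from $0$ and are smooth on $[-1,0]$, and $(\BA)$ holds. Since $\vp(-1)=-|x|^2/2$, we have $a^\e(-1)=\Psi^\e(0)$.

\medskip\noindent{\bf The datum.} Finer descriptions of ground states are given in \cite{GP,KS}. The bound that we need follows from a comparison of energies. Write $a=a^\e_P$, $w=\Psi^\e(0)-a$, $N=\Psi^\e(0)^2-a^2$ and $\delta=\e^{2/3}$. The function $V_0+\mu$ vanishes in $\Omega_{-1}$. By \eqref{PII}, \eqref{asy} and the choice of $k$, the compactly supported function
$$F=-\frac{\e^2}2\Delta a+(V_0+a^2)a$$
satisfies $|F|\lesssim\e^2(|\mu|+\delta)^{-1/2}$. Since $\Psi^\e(0)\ge0$, we have $N^2\ge a^2w^2$. Minimality then gives
\begin{equation}\label{mini}
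0\ge E(a+w)-E(a)\ge\int\frac{\e^2}2|\nabla w|^2+\Big(V_0+\frac54a^2\Big)w^2+\frac14N^2+2Fw .
\end{equation}
On the line,
$$\int f'^2+\big(\tfrac54A^2-Z\big)f^2=\int(f'-hf)^2+\tfrac14A^2f^2\gtrsim\int f'^2+\langle Z\rangle f^2,$$
because this form is positive and its potential is comparable to $|Z|$ at infinity. We apply this along the normals in a thin collar of $\p\Omega_{-1}$. The relative errors are bounded by a constant times the width of the collar. Away from the boundary, $V_0+\frac54a^2$ is bounded below by a positive constant. The localization error is $O(\e^2)\|w\|^2$, and $\e^2\ll\delta$. So \eqref{mini} yields
$$\int\e^2|\nabla w|^2+(|\mu|+\delta)w^2+N^2\lesssim\int\frac{F^2}{|\mu|+\delta}\lesssim\frac{\e^4}\delta .$$
As $(|\mu|+\delta)^{-2}\le\e^{-2}(|\mu|+\delta)$, we conclude that $d^\e\lesssim\e^{2/3}$.

\medskip\noindent{\bf Conclusion.} The right-hand side of \eqref{est} is now $O(\e^\gamma)$ for all $\gamma<1/5$. By Theorem \ref{main}(i), $\|a^\e_{\rm app}-\sqrt\rho\|\lesssim\eta^3$, which gives the first assertion. In the other two, $l\simeq\delta(\tau)$. A change of variables shows that the $L^2_yH^1_X$ norm of $l^{-1/2}w(y+lX\mathbf n)$ is at most $C\|w\|_\tau$. It is therefore enough to check the limits for $a_{\rm app}^\e$. They follow from $\mu(\tau,y+lX\mathbf n)=lX+O(l^2)$ and, when $|\tau|/\eta\to\infty$, from Theorem \ref{main}(i). \qed

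\appendix
\section{A lemma about the Hastings--McLeod solution}

The solution $A$ of \eqref{PII} is positive, with $A'>0$. Its asymptotic expansions at $\pm\infty$ may be differentiated term by term \cite{HM,FIKN}. With $h=A'/A$ and $W=h^2-h'$, they give
\begin{equation}\label{asy}
\begin{aligned}
A&=\sqrt Z\,\big(1-\tfrac18Z^{-3}+O(Z^{-6})\big),&W&=O(Z^{-2})&&\text{as }Z\to+\infty,\\
h&=|Z|^{1/2}+O(|Z|^{-1}),&W&=|Z|+O(|Z|^{-1/2})&&\text{as }Z\to-\infty,
\end{aligned}
\end{equation}
with the corresponding bounds for derivatives. We say that $F$ has order $j$ at $+\infty$ if $F^{(l)}=O(Z^{j-l})$ for all $l$.

\begin{lem}\label{HMlem}
{\rm(a)} We have
\begin{equation}\label{Weq}
W'+2hW=1-2Zh\qquad\text{and}\qquad W'\le0\quad\text{on }\R .
\end{equation}
{\rm(b)} Let $F$ be smooth, bounded with all its derivatives on $(-\infty,0]$, and of order $j\ge-2$ at $+\infty$. Then the equations $(2A^2-\Delta_A)v_1=F$ and $\Delta_Av_2=F$ have solutions which depend linearly and continuously on $F$, and whose derivatives all grow at most polynomially at $-\infty$. At $+\infty$, $v_1$ has order $j-1$ and $v_2$ has order $j+2+\gamma$ for all $\gamma>0$.
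\end{lem}

\noindent{\it Proof.} (a) Let $P=A^2$ and $M=\int_{-\infty}^ZP$. Equation \eqref{PII} reads $h'+h^2=P-Z$, and a differentiation shows that $M=P(h^2+Z-P/2)$. Hence $W=2M/P-Z$, which gives the identity in \eqref{Weq}. It also gives
$$f\equiv-P^2W'=4hPM-P^2,\qquad f'=2MP'' .$$
By \eqref{asy}, $f$ tends to $0$ at $\pm\infty$. If $f$ were negative somewhere, it would have a negative minimum, at which $P''=0$ and $P'''\ge0$. Now $P''=2P(h^2+P-Z)$. So at this point $Z=h^2+P$ and $h'=-2h^2$, and therefore
$$P'''=2P\,(2hP-1-4h^3),\qquad f=P^2(2hP-1+8h^3).$$
It follows that $f\ge12h^3P^2>0$, a contradiction.

(b) We take $v_2(0)=0$ and $v_2'=A^{-2}\int_{-\infty}^ZA^2F$. Since $A$ is increasing, the bounds on $v_2$ and $v_2'$ follow from \eqref{asy}, and higher derivatives are given by the equation.

The equation for $v_1$ is $\mathcal M(Av_1)=AF$, where
$$\mathcal M=-\p_Z^2+3A^2-Z=(\p_Z-h)^*(\p_Z-h)+2A^2 .$$
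This operator is positive, and its potential is a symbol comparable to $|Z|$ at infinity. So it is an isomorphism of the Schwartz space and of its dual. By repeated division by the potential for large $|Z|$, its inverse lowers the order of symbols by one. Thus $Av_1$ is a symbol of order $j-\frac12$. At $-\infty$, $A^2v_1$ and $A^2v_1'$ tend to $0$. Hence $v_1'=A^{-2}\int_{-\infty}^ZA^2(2A^2v_1-F)$ is bounded there, and the equation gives the higher derivatives. \qed

\end{document}
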